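# Semi-random transpositions mix like independent cards

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a semi-random transposition shuffle of $n$ cards, we locate the mixing time of $k$ cards to within $O(n)$ steps, using only the law of a single card. In chi-square distance this holds for every left-hand sequence and every $k\le n$. In total variation it holds for every sequence when $k\le(1-\delta)n$, and for every $k$ once the left hand has visited all positions. We deduce that the cyclic-to-random shuffle has cutoff at $0.16187\ldots\,n\log k$ whenever $k\to\infty$, including $k=n$, and we find the profile for the whole deck. We also exhibit a semi-random transposition shuffle that mixes the whole deck in $O(n)$ steps.

## 1. Introduction

Fix $n\ge2$ and a sequence $L_1,L_2,\dots$ in $[n]$. Let $R_1,R_2,\dots$ be independent and uniform on $[n]$, and put
$$X_0=\mathrm{id},\qquad X_t=(L_t\;R_t)X_{t-1}.$$
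Thus $X_t(x)$ is the position of the card that started at $x$. We say that position $L_t$ is *visited* at time $t$. Let $t_{\rm cov}\le\infty$ be the first time by which every position has been visited. The *cyclic-to-random* shuffle has $L_t\equiv t \pmod n$.

For $S\subset[n]$, let $d_S(t)$ and $\chi_S^2(t)$ be the total variation and chi-square distances of $X_t|_S$ from a uniform injection $S\to[n]$. Let $d_k$ and $\chi_k^2$ be their maxima over $|S|=k$, and let $t^k_{\rm mix}(\varepsilon)=\min\{t:d_k(t)<\varepsilon\}$. Throughout, $p=p_t=(1-1/n)^t$, and $(n)_j$ is the falling factorial. The letters $C,c$ denote positive absolute constants that may change from line to line.

### Previous results

Pymar [P] proved that for $k=o(\sqrt{n/\log n})$ and large $n$,
$$t^k_{\rm mix}(\varepsilon)\le t^1_{\rm mix}((\varepsilon-\delta)/k),\qquad t^k_{\rm mix}(1/4)\le n(\log k+3/2).\tag{1}$$

For the whole deck, Mossel, Peres and Sinclair [MPS] proved an $O(n\log n)$ bound for every sequence. Saloff-Coste and Zúñiga [SZ] and Ganapathy [G] improved this to $n\log n+O(n)$; see [M2] for a recent review. It is asked in [MPS] whether every sequence needs at least $cn\log n$ steps.

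Aldous and Diaconis [AD] posed the problem of analysing the cyclic-to-random shuffle, and Mironov [M1] gave the first $O(n\log n)$ bound. To my knowledge, the best bounds for the whole deck are $(0.123+o(1))n\log n$ from below [MPS] and $n\log n+O(n)$ from above. For $k=o(\sqrt{n/\log n})$, Pymar obtained the upper bound $0.5006\,n(\log k+C)$. He left cutoff open for both partial and full mixing.

### New results

The first theorem removes the restriction on $k$ from the universal bound in (1).

**Theorem 1.** For every sequence $L$, deterministic or random and independent of $R$, and for all $1\le k\le n$ and $t\ge0$,
$$d_k(t)\le p_t\min\Big\{2k,\ \sum_{a=0}^{k-1}\frac{n-1}{n-a}\Big\}.$$
Moreover $t^k_{\rm mix}(1/4)\le\lceil n(\log k+8/5)\rceil$. For $k\le n/5$, the constant $8/5$ can be replaced by $3/2$.

The main theorem replaces the reduction in (1) by a two-sided one. Put $P_t(x,y)=\mathbb P(X_t(x)=y)$ and
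$$g_x(y)=nP_t(x,y)-1,\qquad v_x(t)=\frac1n\sum_y g_x(y)^2,\qquad h_x(t)=\frac1n\sum_y\frac{g_x(y)^2}{2+g_x(y)}.$$
So $v_x$ is the chi-square distance of card $x$ from uniform, and $h_x$ is comparable to its squared Hellinger distance. Let $V_k(t)$ and $H_k(t)$ be the sums of the $k$ largest values of $v_x(t)$ and of $h_x(t)$. Set
$$t_V=\min\{t:V_k(t)\le1\},\qquad t_H=\min\{t:H_k(t)\le 1\}.$$
Up to $O(n)$, these are the times at which $k$ *independent* cards would mix in the two distances.

**Theorem 2.** For every deterministic sequence $L$ and all $1\le k\le n$:

(a) $\chi_k^2(t)\ge c\,e^{2(t_V-t)/n}$ for $t<t_V$, and $\chi_k^2(t)\le Ce^{-2(t-t_V)/n}$ for $t\ge t_V+Cn$.

(b) For all $t$,
$$1-Ce^{(t-t_H)/n}\le d_k(t)\le Ce^{-(t-\max(t_H,t_{\rm cov}))/n}.$$
If $k\le(1-\delta)n$, then also $d_k(t)\le C_\delta e^{-(t-t_H)/n}$, where $C_\delta$ depends only on $\delta>0$.

(c) $t^k_{\rm mix}(\varepsilon)\le t^1_{\rm mix}(1/(2k))+n\log(C/\varepsilon)$ for $0<\varepsilon<1$.

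In particular, for $k\le(1-\delta)n$, every sequence with $t_H/n\to\infty$ has $k$-partial cutoff with window $O(n)$.

Let $\zeta=\alpha+i\omega=2.088843\ldots+7.461489\ldots i$ be the root of $e^z=1+z$ with smallest positive imaginary part. This root already appears in [MPS]. Let $\Phi$ be the standard normal distribution function.

**Theorem 3.** For the cyclic-to-random shuffle, uniformly in $1\le k\le n$,
$$t^k_{\rm mix}(\varepsilon)=\frac{n\log k}{2(1+\alpha)}+O_\varepsilon(n),\qquad \frac1{2(1+\alpha)}=0.16187\ldots$$
For the whole deck, uniformly in $t$ as $n\to\infty$,
$$d_n(t)=2\Phi\Big(\tfrac12\sqrt{\mathcal V_n(t)}\Big)-1+o(1),\qquad 
\mathcal V_n(t)=\frac n2e^{-2(1+\alpha)t/n}\Big(\frac{|\zeta|^2}{\alpha^2}+\cos\frac{2\omega t}{n}\Big).$$

**Theorem 4.** Suppose the left hand first visits $1,\dots,n$ in order. It then visits all positions once more, one residue class modulo $\lceil\sqrt n\rceil$ at a time, and continues arbitrarily. Then $d_n(t)\le Ce^{-t/n}$. The same bound holds if the first two sweeps are made in independent uniformly random orders.

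This answers the question of [MPS] negatively. The order $n$ is optimal, since $t$ steps reach at most $n^t$ permutations.

**Scope.** For random $L$, Theorem 2 applies conditionally on $L$. It does not locate the total variation mixing time in one case: $k=n-o(n)$, with some position still unvisited long after $t_H$. There it gives (c) and $t_H-O_\varepsilon(n)\le t^k_{\rm mix}(\varepsilon)\le t_V+O_\varepsilon(n)$.

The central step is Proposition 8. It controls the joint correlations of up to $n/100$ cards by one-card quantities.

## 2. Harmonic functions and levels

Give $S_n$ the uniform probability measure, with $L^2$ norm $\|\cdot\|$. Unnormalised Euclidean norms are written $|\cdot|_2$. Let $F_t=n!\,\mathbb P(X_t=\cdot)$, and let $E_A$ be conditional expectation given $\sigma|_A$. Then $1+\chi_S^2(t)=\|E_SF_t\|^2$, and $E_S$ commutes with the steps of the shuffle.

A partition $\lambda=(n-j,\mu)$, with $\mu\vdash j$, has *level* $j$. Write $F^{(j)}$ for the projection of $F$ on the isotypic components of level $j$. We use the following standard facts, in which $d_\lambda$ denotes dimension.

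* By the branching rule, the rank of $E_A$ in the irreducible representation $\lambda$ is the number of standard tableaux of shape $\lambda/(n-|A|)$. This is $0$ if $|A|<j$, is $d_\mu$ if $|A|=j$, and is always at most $\binom{|A|}jd_\mu$. In particular $d_\lambda\le\binom njd_\mu$.
* Multiplication by $\mathrm{sgn}$ exchanges the component of $\lambda$ with that of its conjugate $\lambda'$.
* Each step of the shuffle is self-adjoint. Its eigenvalues on $\lambda$ are $(1+b)/n$, where $b$ is the content of a removable box [FOW]. Hence

$$\text{one step has norm at most }\max(\lambda_1,\lambda_1'-2)/n\text{ on the component }\lambda.\tag{2}$$

For $|S|=k$, the first fact gives
$$\|E_SF_0^{(j)}\|^2\le\sum_{\mu\vdash j}\binom nj\binom kjd_\mu^2\le\frac{(kn)^j}{j!}.$$
Combining this with (2), as in [SZ, G], we get
$$1+\chi_k^2(t)\le e^{knp^2}\quad(k\le n/2),\qquad 1+\chi_n^2(t)\le(1+p^4)e^{n^2p^2}.\tag{3}$$

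Let $\Omega_T$ be the set of injections $T\to[n]$. Call $f:\Omega_T\to\mathbb R$ *harmonic* if its sum over any one coordinate is zero whenever the others are fixed. The space $\mathcal H_T$ of such functions is invariant under permutations of positions and of coordinates. We regard it as a subspace of $L^2(S_n)$, with orthogonal projection $\Pi_T$.

**Lemma 5.** If $|T|=j$, then $\Pi_TF=E_TF^{(j)}$. Moreover,
$$\|F^{(j)}\|^2\le\sum_{|T|=j}\|\Pi_TF\|^2.\tag{4}$$
If $|S|\le(1-\delta)n$ and $j\le\delta n/2$, then
$$\|E_SF^{(j)}\|^2\le(1+2/\delta)^j\sum_{T\subset S,\,|T|=j}\|\Pi_TF\|^2.\tag{5}$$

*Proof.* The operator $\sum_{|T|=j}E_T$ is central. Taking traces, it acts on a level-$j$ component by the scalar $\binom njd_\mu/d_\lambda\ge1$. Thus
$$\|F^{(j)}\|^2\le\sum_{|T|=j}\|E_TF^{(j)}\|^2.\tag{6}$$

Let $f\in\mathcal H_T$, let $S$ be any set of size $k$, and put $r=|T\setminus S|$. Then
$$E_Sf(\sigma)=\frac{(-1)^r}{(n-k)_r}\sum_\iota f(\sigma\circ\iota),\tag{7}$$
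where $\iota$ runs over the injections $T\to S$ that fix $T\cap S$ pointwise. Indeed, $(n-k)_rE_Sf(\sigma)$ is the sum of
$$f(z)\prod_{x\in T\setminus S}(1-\mathbf 1_{z_x\in\sigma(S)})$$
over those $z\in\Omega_T$ that agree with $\sigma$ on $T\cap S$. When the product is expanded, harmonicity removes every term except the one containing all $r$ indicators.

By (7), $E_Sf=0$ when $|S|<j$. By (6), $f$ therefore has no component of level below $j$. It has none above $j$, because $f=E_Tf$. Conversely, $E_TF^{(j)}$ is harmonic, since each $E_{T\setminus\{x\}}$ annihilates it. This proves the first assertion and (4).

By (7) and duality,
$$\|\Pi_TE_SF\|\le\frac1{(n-k)_r}\sum_\iota\|\Pi_{\iota(T)}F\|.$$
The sum has at most $k^r$ terms. For fixed $r$, each $j$-subset of $S$ equals $\iota(T)$ for exactly $\binom jr(n-k)_r$ pairs $(T,\iota)$. Apply (4) to $E_SF$ and use Cauchy–Schwarz. This gives (5) with the constant $\sum_r\binom jrk^r/(n-k)_r\le(1+2/\delta)^j$. ∎

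## 3. Proof of Theorem 1

The next lemma combines Pymar's one-card coupling with a signed form of Broder's marking argument (see [MPS]).

**Lemma 6.** If $x\notin S$, then
$$d_{S\cup\{x\}}(t)\le d_S(t)+p_t\,\frac{n-1}{n-|S|}.$$

*Proof.* For a placement $\xi$ of some of the cards, let $[\xi]$ be the uniform law on decks extending $\xi$. A *dipole of order $a$* is a signed measure
$$[\xi,x\mapsto y]-[\xi,x\mapsto y'],$$
where $\xi$ places $a\le n-2$ cards, $x$ is any other card, and $y\ne y'$ are free positions. Give this dipole the *value* $1/(n-a-1)$. We claim that one step maps it to a nonnegative combination of dipoles whose total value is at most $1-1/n$ times as large.

Every fixed transposition maps the dipole to a dipole of order $a$. Suppose first that $L$ is not occupied in $\xi$. The contributions of $R=y$ and $R=y'$ then add up to a single dipole or to zero. So there are at most $n-1$ dipoles of order $a$, each with weight $1/n$.

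Suppose instead that $L=\xi(i)$, and let $\xi'$ be $\xi$ without card $i$. The $a-1$ choices of $R$ occupied in $\xi'$ give dipoles of order $a$. The other choices add up to
$$(n-a)\big([\xi',x\mapsto y]-[\xi',x\mapsto y']\big)+\big([\xi',x\mapsto L,i\mapsto y]-[\xi',x\mapsto L,i\mapsto y']\big).$$
The total value is
$$\frac an\cdot\frac1{n-a-1}+\frac{n-a}n\cdot\frac1{n-a}=\frac{1-1/n}{n-a-1}.$$
This proves the claim.

Every dipole has total variation norm $1$ and value at least $1/(n-1)$. So after $t$ steps, a dipole of order $a$ has norm at most $p_t(n-1)/(n-a-1)$. With $a=|S|$, the measure $[\mathrm{id}|_{S\cup\{x\}}]-[\mathrm{id}|_S]$ is a sum of $n-a-1$ dipoles, each with weight $1/(n-a)$. Finally, the shuffle started from $[\mathrm{id}|_S]$ is at distance exactly $d_S(t)$ from uniform, and likewise for $S\cup\{x\}$. ∎

*Proof of Theorem 1.* By convexity we may take $L$ deterministic. Lemma 6 gives the bound by the sum, which is at most $2k$ when $k\le n/2$. If $k>n/2$, we may assume $np\le1$. Then (3) gives $\chi_n^2\le2n^2p^2$, so $d_k\le np\le2kp$.

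For $k\le n/5$ the sum is at most $5k\log(5/4)$, and $5\log(5/4)e^{-3/2}<1/4$. For $k>n/5$ and $p\le e^{-8/5}/k$, (3) gives
$$\chi_k^2\le\max\big\{\exp(5e^{-3.2}),\ (1+e^{-6.4})\exp(4e^{-3.2})\big\}-1<1/4.$$
Hence $d_k<1/4$. ∎

## 4. A collision bound

**Lemma 7.** Let $X,X'$ be independent copies of a semi-random shuffle of $m$ cards, with the same finite left-hand sequence. If every position of $I$ is visited, then
$$\mathbb P(X|_I=X'|_I)\le C^mm^{-|I|}.$$
The constant does not depend on the number of steps.

*Proof.* **Step 1: the connected case.** Consider any shuffle of $a$ cards with $N$ steps. Let $\mathcal G_s$ be the graph on the positions with edges $\{L_r,R_r\}$, $r\le s$. We show that for any set $I$,
$$\mathbb P(\mathcal G_N\text{ is connected and }X_N\text{ fixes }I\text{ pointwise})\le C^aa^{-|I|}.\tag{8}$$

Put $\theta_s=a(1+\frac1{2a})^{s-N}$ and $\phi_s(\ell)=1+\theta_s/\ell^2$. Define
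$$\Psi_s=\prod_{\text{cycles }O\text{ of }X_s}\phi_s(|O|)\prod_{\text{components }B\text{ of }\mathcal G_s}\frac8{\phi_s(|B|)}.$$
Then $\Psi_0=8^a$. Condition on the first $s-1$ steps and write $\phi=\phi_s$. Let $Y$ be the sum of $y_O=1-1/\phi(|O|)$ over the cycles of $X_{s-1}$ that do not contain $L_s$.

We have $\phi_s/\phi_{s-1}=1+(1-1/\phi_{s-1})/(2a)$. So replacing $\phi_{s-1}$ by $\phi_s$ multiplies $\Psi_{s-1}$ by at most $\exp((Y+\theta_s)/(2a))$. Now perform step $s$. If $R_s\ne L_s$, there are three cases.

* A cycle splits into lengths $i\le\ell-i$. The factor is $\phi(i)\phi(\ell-i)/\phi(\ell)\le1+5\theta_s/i^2$, because $\phi(\ell-i)/\phi(\ell)\le\min(4,\phi(i))$. Each $i$ arises from at most two values of $R_s$.
* The cycle of $L_s$ merges with a cycle $O$ in the same component. The factor is at most $1/\phi(|O|)\le1-y_O/2$.
* The cycle $O'$ of $L_s$ merges with a cycle $O$ in another component. Call the components $B'\supset O'$ and $B\supset O$. The factor is at most
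$$\frac{4\phi(\min(|B|,|B'|))}{8\phi(\min(|O|,|O'|))}\le\frac12\le1-\frac{y_O}2.$$

The mean factor is thus at most $1+(17\theta_s-Y/2)/a$. The two terms in $Y$ cancel, and $\mathbb E\Psi_s\le e^{18\theta_s/a}\,\mathbb E\Psi_{s-1}$. Since $\sum_s\theta_s/a\le2a+1$, we get $\mathbb E\Psi_N\le C^a$. On the event in (8), $\Psi_N\ge a^{|I|}$. Markov's inequality proves (8).

**Step 2: summing over components.** The permutation $X'^{-1}X$ is a semi-random shuffle in which every position of $I$ is visited at least twice. Suppose that it fixes $I$ pointwise. Let $B$ be a component of its graph. Put $a=|B|$ and $i_B=|I\cap B|$, and let $N_B$ be the number of visits to $B$.

We claim that $N_B\ge a-1+i_B$. If $B\subset I$, then $N_B\ge2a$. Otherwise $B$ ends with at least $i_B+1$ cycles. It started with $a$ cycles and underwent at least $a-1$ merges, so it also underwent at least $i_B$ splits.

Now fix a partition of $[m]$. The probability that all steps visiting a block $B$ stay inside $B$ is $(|B|/m)^{N_B}$. Given this, the blocks are shuffled independently. By (8), the probability that the blocks are the components and that $I$ is fixed is at most
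$$\prod_B(|B|/m)^{N_B}C^{|B|}|B|^{-i_B}\le C^mm^{-|I|}\prod_B(|B|/m)^{|B|-1}.$$
By Cayley's formula, the sum of the last product over all partitions equals the sum of $m^{-\#\text{edges}}$ over rooted forests on $[m]$. Each vertex has at most one parent, so this sum is at most $2^m$. ∎

## 5. Many-card correlations

Write $g_T(z)=\prod_{x\in T}g_x(z_x)$.

**Proposition 8.** Let $1\le j=|T|\le n/100$, $\nu\in\{0,1\}$ and $f\in\mathcal H_T$. Put
$$\eta=\sqrt{pj/n},\qquad \kappa=\Big(1-\frac{j+2\nu}n\Big)^tp^{-j}\le p^{2\nu}.$$
Then, for every sequence $L$ and every $t$,
$$\Big|\frac{(-1)^{\nu t}}{\kappa}\mathbb E\big[\mathrm{sgn}(X_t)^\nu f(X_t|_T)\big]-\frac1{n^{j}}\sum_{z\in\Omega_T} f(z)g_T(z)\Big|\le \frac{C^j|f|_2}{n^{j/2}}\sum_{\emptyset\ne A\subset T}\eta^{|A|}\prod_{x\in T\setminus A}\sqrt{v_x}.\tag{9}$$
Consequently,
$$\|\Pi_T(\mathrm{sgn}^\nu F_t)\|^2\le p^{4\nu}C^j\prod_{x\in T}(v_x+pj/n).\tag{10}$$

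Inequality (10) follows from (9) by Cauchy–Schwarz and duality, since $n^{-j/2}|f|_2\le\|f\|$. The rest of this section proves (9).

### 5.1 An exact expansion

Define
$$M_sf(z)=\frac1n\Big(\sum_Rf((L_s\,R)\circ z)-2\nu f(z)\Big).$$
The expectation in (9) equals $(-1)^{\nu t}(M_1\cdots M_tf)(\mathrm{id}|_T)$. Each $M_s$ preserves $\mathcal H_T$ and commutes with permutations of coordinates. For harmonic $f$,
$$nM_sf(z)=\begin{cases}(n-j-2\nu)f(z)+\sum_{x\in T}f(z^{x\to L_s})&\text{if }L_s\notin z(T),\\ Y_xf(z)&\text{if }z_x=L_s.\end{cases}\tag{11}$$
Here $z^{x\to L_s}$ is $z$ with coordinate $x$ replaced by $L_s$, and
$$Y_xf(z)=\sum_{x'\in T\setminus\{x\}}f(z\circ(x\,x'))-2\nu f(z).$$
In the second case of (11), the terms with $R\notin z(T\setminus\{x\})$ have cancelled by harmonicity.

A set $\gamma\subset\{1,\dots,t\}$ describes a walker that starts at $x$, moves to $L_s$ at each time $s\in\gamma$, and otherwise stays put. Call $\gamma$ a *route from $x$* if it contains every time $s$ at which the walker is already at $L_s$. Such times are *bounces*, and $\beta(\gamma)$ is their number.

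If a nonempty route ends at $y$, then $\max\gamma$ is the time of the last visit to $y$. Put $\gamma^\circ=\gamma\setminus\{\max\gamma\}$. Walkers with distinct starting points and disjoint routes never share a position.

Let $q=1/(n-j-2\nu)$. Iterating (11), and commuting each $Y_x$ through to $f$, gives
$$(M_1\cdots M_tf)(\mathrm{id}|_T)=\kappa p^j\sum_{(\gamma_x)_{x\in T}\text{ disjoint}}q^{\sum_x|\gamma_x|}\,(\Xi f)(z).\tag{12}$$
Here $z$ lists the endpoints of the routes. The operator $\Xi$ is a time-ordered product with one factor $Y_x$ for each bounce of $\gamma_x$. In particular, $\Xi$ does not depend on the routes that have no bounce.

### 5.2 Sums over a single route

Put $w=1.1/n$ and $D=e^{t/(2n)}\le p^{-1/2}$. Our assumption on $j$ gives $1.05q\le w$ and $40jw\le1$.

**Lemma 9.** For all $x,y$ and all numbers $u_s\ge0$,
$$\sum_{\substack{\gamma:x\to y,\ \gamma\ne\emptyset\\ \beta(\gamma)=0}}\ \prod_{s\in\gamma^\circ}(w+u_s)\le20D\exp\Big(20\sum_su_s\Big),\tag{13}$$
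$$\sum_{\gamma\text{ from }x}w^{|\gamma|-\beta(\gamma)}20^{-\beta(\gamma)}\le23D.\tag{14}$$

*Proof.* Let $A_s$ be the set of $r<s$ such that $L_r$ is not visited during $(r,s]$. It has at most $n$ elements, so
$$w\sum_{r\in A_s}e^{(r-s)/(2n)}\le2.2(1-e^{-1/2})<0.9.$$

Let $a_s$ be the sum in (13) for routes up to time $s$ with maximum $s$. Removing the maximum gives $a_s\le1+\sum_{r\in A_s}(w+u_r)a_r$. By induction,
$$a_s\le20e^{s/(2n)}\prod_{r<s}(1+20u_r).$$
Indeed, the term $1$, the terms in $w$, and the telescoping terms in $u_r$ contribute at most $0.05$, $0.9$ and $0.05$ times this bound. This proves (13).

Let $b_s$ be the sum in (14) for routes up to time $s$ that have maximum $s$ and at least one non-bounce. Up to any given time, exactly one route consists only of bounces, and it has weight at most $1$. Therefore
$$b_s\le w\Big(1+\sum_{r\in A_s}b_r\Big)+\frac1{20}\max_{r<s}b_r.$$
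By induction $b_s\le20we^{s/(2n)}$. Summing over the at most $n$ last-visit times, and adding the all-bounce route, proves (14). ∎

### 5.3 Estimating the expansion

In (12), fix the set $I$ of walkers that bounce, and fix their routes. This determines $\Xi$, the endpoints $z_I$, the total number $\beta$ of bounces, and the set $W=\bigcup_{x\in I}\gamma_x$.

The other routes have no bounce, avoid $W$, and are pairwise disjoint. We remove the last condition by inclusion–exclusion, as in correlation-error expansions such as [PS]:
$$\mathbf 1\{\gamma_{T\setminus I}\text{ disjoint}\}=\sum_{J\subset T\setminus I}\psi(\gamma_J),\qquad \psi(\gamma_J)=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\mathbf 1\{\gamma_{J'}\text{ disjoint}\}.$$
We have $|\psi(\gamma_J)|\le2^{|J|}$. Also $\psi(\gamma_J)=0$ unless every route in $J$ meets another route in $J$.

The corresponding part of the sum in (12) becomes
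$$q^{|W|}\sum_{J\subset T\setminus I}\ \sum_{z\in\Omega_T:\,z|_I=z_I}(\Xi f)(z)\,K_J(z|_J)\prod_{x\in T\setminus(I\cup J)}G_x(z_x).\tag{15}$$
Here $G_x(y)=\sum q^{|\gamma|}$ and $K_J=\sum\psi(\gamma_J)\prod_{x\in J}q^{|\gamma_x|}$. Both sums run over bounce-free routes that avoid $W$ and have the given endpoints. Put $\rho=D\sqrt j/n$. We estimate the three kinds of factor in (15).

**Routes that meet.** We claim that
$$|K_J|_2\le(C\rho)^{|J|}.\tag{16}$$
Let $m=|J|\ge1$ and fix distinct endpoints. Contributing routes are nonempty, so their maxima are fixed and distinct. Consider the families with $\sum_x|\gamma_x|=M$.

Order $J$. Let $U_x$ consist of the $m$ maxima together with all elements of the routes that precede $\gamma_x$. Then $|U_x|\le M$. Since every route meets another,
$$\sum_x|\gamma_x^\circ\cap U_x|=M-\Big|\bigcup_x\gamma_x\Big|\ge m/2.$$
It follows that
$$q^M\le1.05^{-M}(M/n)^{m/2}\prod_{x\in J}w^{|\gamma_x|}(1+n/M)^{|\gamma_x^\circ\cap U_x|}.$$

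Sum over the routes from last to first, keeping only the constraints $|U_x|\le M$. By (13) with $u_s=(wn/M)\mathbf 1_{U_x}(s)$, each sum is at most $CD/n$. Since $\sum_M1.05^{-M}M^{m/2}\le(Cm)^{m/2}$, we obtain the pointwise bound
$$|K_J|\le\big(CD\sqrt j\,n^{-3/2}\big)^m.$$
This implies (16).

**Unconstrained routes.** We claim that, for some constant $c_x$,
$$G_x=c_x+\frac{g_x}{np}+r_x,\qquad |r_x|_2\le C\rho\sqrt{1+|W|/j}.\tag{17}$$
Let $G_x^0$ be $G_x$ with $W=\emptyset$ and with $q$ replaced by $1/(n-1)$. When $j=1$ and $\nu=0$, we have $Y_x=0$. In that case (12) says that $P_t(x,\cdot)-pG_x^0$ is orthogonal to every mean-zero function. Thus $G_x^0-g_x/(np)$ is constant, and it remains to bound $G_x-G_x^0$.

The empty route contributes equally to both. For $\ell\ge1$, we have $0\le q^\ell-(n-1)^{-\ell}\le C(j/n)w^\ell$. By (13), changing the weight therefore costs at most $CDj/n^2$ at each endpoint, and at most $C\rho$ in Euclidean norm.

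Next, the nonempty routes to $y$ that meet $W$ have total weight at most $CD/n$. If the last visit to $y$ is not in $W$, then (13) with $u_s=\mathbf 1_W(s)/|W|$ improves this to $CD|W|/n^2$. At most $|W|$ endpoints have their last visit in $W$. So the removed weights have maximum at most $CD/n$ and sum at most $CD|W|/n$. Their Euclidean norm is at most $CD\sqrt{|W|}/n$. This proves (17).

**Bouncing routes.** We claim that
$$\sum_{z:\,z|_I=z_I}(\Xi f)(z)^2\le(2j)^{2\beta}C^jj^{-|I|}|f|_2^2.\tag{18}$$
Since $|Y_xf(z)|\le2\sum_{x'\in T}|f(z\circ(x\,x'))|$, we have
$$|\Xi f(z)|\le(2j)^\beta\,\mathbb E|f(z\circ\pi)|,$$
where $\pi^{-1}$ is a semi-random shuffle of the set $T$ that visits every element of $I$.

Let $N(z,z')=\mathbb P(z\circ\pi=z')$, with rows restricted to $z|_I=z_I$. Every row sum of the symmetric nonnegative matrix $NN^{\mathsf T}$ equals $\mathbb P(\pi^{-1}|_I=\pi'^{-1}|_I)$, where $\pi'$ is an independent copy of $\pi$. By Lemma 7, $\|N\|_{\rm op}^2\le C^jj^{-|I|}$. This proves (18).

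**Conclusion.** Substitute (17) into (15). The constants $c_x$ contribute nothing, because $\Xi f$ is harmonic. Expand the remaining product. Let $B$ be the set of coordinates that receive $r_x$, and put $A=I\cup J\cup B$.

The term with $A=\emptyset$ is $(np)^{-j}\sum_zf(z)g_T(z)$. By Cauchy–Schwarz and (16)–(18), any other term has absolute value at most
$$C^j|f|_2\;q^{|W|}(1+|W|/j)^{j/2}(2j)^\beta j^{-|I|/2}\;\rho^{|J|+|B|}\prod_{x\in T\setminus A}\frac{\sqrt{v_x}}{p\sqrt n}.$$

We have $q^{|W|}(1+|W|/j)^{j/2}\le C^jw^{|W|}$. Now sum over the bouncing routes, dropping their disjointness. By (14), each $x\in I$ contributes at most
$$j^{-1/2}\sum_{\gamma:\,\beta(\gamma)\ge1}w^{|\gamma|}(2j)^{\beta(\gamma)}\le j^{-1/2}\cdot40jw\cdot23D\le C\rho.$$
Finally, $\rho\le\eta/(p\sqrt n)$, and each $A$ arises from at most $3^j$ triples $(I,J,B)$. Multiplying by $p^j$ gives (9). ∎

## 6. Proof of Theorem 2

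**Proposition 10.** Let $0<\delta\le1/2$, and suppose that $S=[n]$ or $|S|\le(1-\delta)n$. If $\sum_{x\in S}v_x(t)\le6$, then
$$\chi_S^2(t+s)\le C_\delta e^{-2s/n}\qquad\text{for }s\ge C_\delta n.$$

*Proof.* Put $\epsilon=\delta/100$. If $n<2/\epsilon$, the claim follows directly from (2). So assume $n\ge2/\epsilon$.

First, $\|E_SF_t\|^2\le C^n$. If every position of $S$ has been visited, this follows from Lemma 7. Otherwise $P_t(x,x)\ge p$ for some $x\in S$. Then $v_x\le6$ forces $p\le4/\sqrt n$, and (3) applies.

For $1\le j\le\epsilon n$, Lemma 5 and (10) give
$$\|E_SF_t^{(j)}\|^2\le C_\delta^j\sum_{T\subset S,\,|T|=j}\ \prod_{x\in T}(v_x+j/n)\le C_\delta^j\frac{(6+j)^j}{j!}\le (7eC_\delta)^j.$$
If $S=[n]$, the same bound holds for $(\mathrm{sgn}\,F_t)^{(j)}$ with $0\le j\le\epsilon n$. This covers the partitions with $\lambda_1'\ge(1-\epsilon)n$. If $|S|\le(1-\delta)n$, those partitions do not occur in $E_SF_t$, since there $\lambda_1'\le|S|+1$.

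Apply (2) for $s$ further steps and enlarge $C_\delta$. We obtain
$$\chi_S^2(t+s)\le\sum_{j\ge1}C_\delta^je^{-2js/n}+\sum_{j\ge0}C_\delta^je^{-2(j+2)s/n}+C^ne^{-2\epsilon s}.$$
This implies the claim. ∎

The one-card law satisfies
$$P_t(x,L_t)=\frac1n,\qquad P_t(x,y)=\Big(1-\frac1n\Big)P_{t-1}(x,y)+\frac1nP_{t-1}(x,L_t)\quad(y\ne L_t).\tag{19}$$

**Lemma 11.**

(i) $h_x\le v_x$ and $h_x\le2d_{\{x\}}$.

(ii) Each step multiplies $v_x$ by at most $(1-1/n)^2$, and $h_x$ by at most $1-1/n$.

(iii) If $x$ has been visited by time $t$, then $v_x\le3h_x$. Otherwise $h_x\ge p-3/n$.

*Proof.* Part (i) follows from $g_x\ge-1$.

The contraction of $v_x$ is (2) at level one. For $h_x$, note that the one-card kernel is a mixture of the jump to $L_t$, with weight $1/n$, and another Markov kernel. The functional $\sum_y(\mu(y)-\mu'(y))^2/(\mu(y)+\mu'(y))$ is jointly convex and does not increase under Markov kernels. This gives (ii).

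Before the first visit to $x$, (19) shows that $P_t(x,y)\le1/n$ for $y\ne x$. From that visit on, $\max_yP_t(x,y)\le2/n$, so $v_x\le3h_x$. If $x$ is unvisited, the single term $y=x$ gives $h_x\ge P_t(x,x)-3/n\ge p-3/n$. ∎

For the lower bounds we use additive test statistics, in the spirit of [W, MPS, M2].

**Lemma 12.** For any real functions $f_x$,
$$\operatorname{Var}\sum_xf_x(X_t(x))\le3\sum_x\operatorname{Var}f_x(X_t(x)).$$
The same holds for a uniform permutation.

*Proof.* At time $s$, the Doob martingale of $f_x(X_t(x))$ is a function of $X_s(x)$. Given the past, two independent choices of $R_s$ produce decks that differ in the positions of at most three cards. Write each conditional variance as half the mean squared difference between these two outcomes. By Cauchy–Schwarz, the conditional variance of the sum of the martingales is at most three times the sum of their conditional variances. Now sum over $s$. Letting $t\to\infty$ gives the uniform case. ∎

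*Proof of Theorem 2.* **(a)** Test against $\sum_{x\in S}g_x(\sigma(x))$. Under the shuffle, its mean is $\sum_Sv_x$. Under the uniform law, its mean is $0$ and its variance is at most $3\sum_Sv_x$. Hence $\chi_k^2\ge V_k/3$, and Lemma 11(ii) gives the lower bound.

For the upper bound, apply Proposition 10 at time $t_V$ with $\delta=1/2$. If $k>n/2$, take $S=[n]$ and use $V_n\le2V_k$ and $\chi_k^2\le\chi_n^2$.

**(b)** Choose $S$ attaining $H_k(t)$, and let $f_x=g_x/(2+g_x)$. The means of $\sum_{x\in S}f_x(\sigma(x))$ under the two laws differ by $H_k$. Since
$$\sum_y(P_t(x,y)+1/n)f_x(y)^2=h_x,$$
the two variances add up to at most $3H_k$. Chebyshev's inequality at the midpoint of the means gives $d_k\ge1-12/H_k$. Lemma 11(ii) now gives the lower bound.

At time $\max(t_H,t_{\rm cov})$ we have $V_k\le3$. So the first upper bound follows from Proposition 10, as in (a). Enlarging the constant makes it valid for all $t$.

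Now let $|S|=k\le(1-\delta)n$. Split $S$ into the set $S_1$ of positions visited by time $t_H$ and the remainder $S_0$. At time $t_H$, Lemma 11(iii) gives $\sum_{S_1}v_x\le3$ and $|S_0|p\le4$. By Lemma 6 and Proposition 10,
$$d_S(t_H+s)\le d_{S_1}(t_H+s)+4\delta^{-1}e^{-s/n}\le C_\delta e^{-s/n}.$$

**(c)** Let $t=t^1_{\rm mix}(1/(2k))$. Then $t\ge t_H$ by Lemma 11(i). If $k\le n/2$ or $t\ge t_{\rm cov}$, use (b). Otherwise some position is unvisited, so $p_t\le1/n+1/(2k)\le2/k$, and Theorem 1 applies. ∎

## 7. The cyclic-to-random shuffle

For a fixed card $x$, put $u_t(y)=(P_t(x,y)-1/n)/p_t$ and $a_t=u_{t-1}(L_t)$. For any sequence $L$, (19) becomes
$$u_t(L_t)=0,\qquad u_t(y)=u_{t-1}(y)+\frac{a_t}{n-1}\quad(y\ne L_t).\tag{20}$$

### 7.1 One card

The one-card eigenvalues were found in [MPS]. We need a uniform expansion of the kernel.

Set $a_t=0$ for $t\le0$. For the cyclic sequence, (20) gives
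$$a_t=u_0(t)\mathbf 1_{t\le n}+\frac1{n-1}\sum_{i=1}^{n-1}a_{t-i}\qquad(t\ge1).$$
Hence
$$\sum_ta_tw^t=\frac{(n-1)(1-w)U(w)}{Q(w)},\qquad U(w)=w^x-\frac1n\sum_{y=1}^nw^y,\qquad Q(w)=w^n-nw+n-1.$$
There is no pole at $w=1$. At every other root of $Q$,
$$Q'(w)=n(n-1)(w-1)/w\ne0,\qquad U(w)=w^x-w.$$
Partial fractions give $a_t=\frac1n\sum_w(w^x-w)w^{-t}$ for $t\ge2$, where the sum is over these roots.

Let $t\ge n$ and $r=(t-y)\bmod n$. Then $u_t(y)=\frac1{n-1}\sum_{i=0}^{r-1}a_{t-i}$. Writing $w=1+z/n$, we obtain
$$g_x(y)=\frac{np}{n-1}\sum_z\frac{(w^x-w)(w^r-1)}z\,w^{-t}.\tag{21}$$
The sum is over the zeros of
$$\psi_n(z)=\frac{(1+z/n)^n-1-z}{z^2}.$$
At these zeros $|w|^n=|1+z|$. Also $|w|\ge1$, because $w+\dots+w^{n-1}=n-1$.

On compact sets, $\psi_n(z)=(e^z-1-z)/z^2+O(1/n)$. The zeros of the limit are simple and non-real. A zero $a+ib$ with $b>0$ satisfies
$$e^a=b/\sin b>1,\qquad 1+a=b\cot b,\qquad b^2=e^{2a}-(1+a)^2.$$
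The first two equations exclude $b\le2\pi$. The third shows that $a$ increases strictly with $b$. There is exactly one zero with $2\pi<b<3\pi$, since $b\cot b-1-\log(b/\sin b)$ decreases from $+\infty$ to $-\infty$ on that interval. This zero is $\zeta$.

By Rouché's theorem, there is therefore $c>0$ with the following property. For large $n$, $\psi_n$ has exactly two zeros with $|1+z|\le e^{\alpha+c}$, and they are $\zeta+O(1/n)$ and its conjugate.

Since $|\psi_n(z)|\le e^{|z|}$ and $\psi_n(0)\ge1/4$, Jensen's formula shows that $\psi_n$ has $O(1+R)$ zeros in $|z|\le R$. Thus $\sum_z|1+z|^{-2}\le C$.

Put $\tau=t/n$. Each of the remaining summands in (21) has modulus at most $C|1+z|^{2-\tau}$. For $\tau\ge4$, they add up to $O(e^{-(\alpha+c)\tau})$. With $\varphi(\xi)=e^{\zeta\xi}-1$, we conclude that for $4\le\tau\le\sqrt n$,
$$g_x(y)=e^{-(1+\alpha)\tau}\Big[2\operatorname{Re}\Big(\frac{\varphi(x/n)\varphi(r/n)}\zeta e^{-i\omega\tau}\Big)+O(e^{-c\tau}+\tau/n)\Big].\tag{22}$$

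Using $e^\zeta=1+\zeta$, one computes
$$\int_0^1\varphi^2=\frac\zeta2,\qquad \int_0^1|\varphi|^2=\frac{|\zeta|^2}{2\alpha}.$$
Squaring (22) and summing over $x$ and $y$ gives
$$V_n(t)=\mathcal V_n(t)\big(1+O(e^{-c\tau}+\tau/n)\big).\tag{23}$$

For $t\ge t_{\rm cov}=n$, Lemma 11 gives $kV_n/(3n)\le H_k\le k\max_{x,y}g_x(y)^2$. Hence $H_k(t)\asymp ke^{-2(1+\alpha)\tau}$ for large $n$ and $C\le\tau\le\sqrt n$. As $H_k$ is nonincreasing in $t$,
$$t_H=\frac{n\log k}{2(1+\alpha)}+O(n).$$
For bounded $n$ this holds trivially. Theorem 2(b) now proves the first assertion of Theorem 3.

### 7.2 The profile

By the first assertion, it suffices to treat $t=n\log n/(2+2\alpha)+O(n)$, along a subsequence on which $V_n(t)\to V\in(0,\infty)$. Then $p\to0$, and $\max|g_x(y)|=O(n^{-1/2})$ by (22). As in Teyssier's work on random transpositions [T], we discard the high levels and then identify each fixed level.

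**High levels.** By (4) and (10), for $1\le j\le n/100$,
$$\|(\mathrm{sgn}^\nu F_t)^{(j)}\|^2\le p^{4\nu}\big(C(V_n/j+p)\big)^j.$$
Also $|\mathbb E\,\mathrm{sgn}(X_t)|\le p^2$. By (2) and Lemma 7 at time $n$, the partitions with $\lambda_1,\lambda_1'<0.99n$ contribute at most $C^n0.99^{2(t-n)}\to0$. Therefore
$$\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|F_t-\sum_{j\le J}F_t^{(j)}\Big\|=0.\tag{24}$$

**A Gaussian statistic.** For a uniform permutation $\sigma$, put
$$Z=\sum_xg_x(\sigma(x)),\qquad e_j=\sum_{|T|=j}g_T(\sigma|_T).$$
The array $g_x(y)$ has zero row and column sums, its largest entry tends to $0$ in modulus, and $n^{-1}\sum_{x,y}g_x(y)^2\to V$. Under these conditions, Hoeffding's combinatorial central limit theorem [H, Theorem 3 and its proof] gives $Z\Rightarrow N(0,V)$, with convergence of all moments.

The sum $\sum_xg_x(\sigma(x))^2$ is bounded, and it tends to $V$ in probability by Lemma 12. All higher power sums are $O(n^{-1/2})$. Define the scaled Hermite polynomials $\mathsf h_j$ by
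$$\sum_j\mathsf h_j(z)s^j=e^{sz-s^2V/2}.$$
Newton's identities then give, for each fixed $j$,
$$\|e_j-\mathsf h_j(Z)\|\to0,\qquad \|e_j\|^2\to V^j/j!.\tag{25}$$

**Fixed levels.** Fix $j\ge1$. In (9) with $\nu=0$, we have $\kappa\to1$ and $\eta=o(n^{-1/2})$. So $\|\Pi_TF_t-\Pi_Tg_T\|=o(n^{-j/2})$, uniformly in $|T|=j$.

Since each $g_x$ has mean zero, $|E_Ag_T|=O(n^{-j/2-1})$ for $A\subsetneq T$. By (5) with $S=T$, the components of $g_T$ of level below $j$ have norm $O(n^{-j/2-1})$. Hence
$$\|\Pi_TF_t-g_T\|=o(n^{-j/2}).$$
Also $\|g_T\|^2=\prod_{x\in T}v_x+O(n^{-j-1})$, so $\sum_T\|g_T\|^2\to V^j/j!$. It follows that
$$\langle F_t^{(j)},e_j\rangle=\sum_T\langle\Pi_TF_t,g_T\rangle\to\frac{V^j}{j!},\qquad \|F_t^{(j)}\|^2\le\sum_T\|\Pi_TF_t\|^2\to\frac{V^j}{j!}.$$
Together with (25), this shows that $\|F_t^{(j)}-\mathsf h_j(Z)\|\to0$.

If $\mathcal N\sim N(0,V)$, the series $\sum_j\mathsf h_j(\mathcal N)$ converges in $L^2$ to $e^{\mathcal N-V/2}$. By (24),
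$$d_n(t)=\tfrac12\|F_t-1\|_1\longrightarrow\tfrac12\mathbb E\big|e^{\mathcal N-V/2}-1\big|=2\Phi(\sqrt V/2)-1.$$
With (23), this completes the proof of Theorem 3. ∎

## 8. Proof of Theorem 4

Consider a sweep in the order $y_1,\dots,y_n$, acting through (20) on a mean-zero vector $u$. Count time from the start of the sweep, and put $A_s=a_1+\dots+a_s$. The resulting vector $u'$ is given by
$$a_s=u(y_s)+\frac{A_{s-1}}{n-1},\qquad u'(y_s)=\frac{A_n-A_s}{n-1}.\tag{26}$$
The discrete Gronwall inequality gives
$$\sum_s|a_s|\le e\sum_y|u(y)|,\qquad \max_s|A_s|\le e\max_s\Big|\sum_{i\le s}u(y_i)\Big|.$$

Start from $u=\delta_x-1/n$ and sweep in the natural order. Extend the result $u'$ by zero to $\mathbb Z$. By (26),
$$\max_y|u'(y)|+\sum_y|u'(y+1)-u'(y)|\le C/n.$$
The sums of $u'$ over any two residue classes modulo $\lceil\sqrt n\rceil$ therefore differ by at most $C/n$. These sums add up to zero, so each of them is $O(1/n)$.

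An initial segment of the second sweep consists of $O(\sqrt n)$ whole classes and $O(\sqrt n)$ further positions. The sum of $u'$ over it is thus $O(n^{-1/2})$. By (26), every entry after the second sweep is $O(n^{-3/2})$. Hence $v_x(2n)\le C/n$ for all $x$, and $V_n(2n)\le C$.

For random sweeps, (26) writes $(n-1)u'(y_s)$ as $\sum_ic_{s,i}u(y_i)$, with deterministic coefficients $|c_{s,i}|\le e$. Since $u$ has mean zero, Lemma 12 gives $\mathbb E|u'|_2^2\le(C/n)|u|_2^2$. After two independent sweeps, $\mathbb EV_n(2n)\le C$.

In both cases, Lemma 11 and Theorem 2(a) give, conditionally on $L$,
$$d_n(t)\le C\sqrt{1+V_n(2n)}\;e^{-t/n}.$$
Averaging over $L$ finishes the proof. ∎

## References

[AD] D. Aldous and P. Diaconis, Shuffling cards and stopping times, *Amer. Math. Monthly* 93 (1986).

[FOW] L. Flatto, A. Odlyzko and D. Wales, Random shuffles and group representations, *Ann. Probab.* 13 (1985).

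[G] M. Ganapathy, Robust mixing, *Electron. J. Probab.* 12 (2007).

[H] W. Hoeffding, A combinatorial central limit theorem, *Ann. Math. Statist.* 22 (1951).

[M1] I. Mironov, (Not so) random shuffles of RC4, *CRYPTO* 2002.

[M2] I. Mironov, Mixing time of the random-pair Monte shuffle, arXiv:2611.03959.

[MPS] E. Mossel, Y. Peres and A. Sinclair, Shuffling by semi-random transpositions, *FOCS* 2004; arXiv:math/0404438.

[P] R. Pymar, Partial mixing of semi-random transposition shuffles, arXiv:1302.2601.

[PS] M. Pulvirenti and S. Simonella, The Boltzmann–Grad limit of a hard sphere system: analysis of the correlation error, *Invent. Math.* 207 (2017).

[SZ] L. Saloff-Coste and J. Zúñiga, Convergence of some time inhomogeneous Markov chains via spectral techniques, *Stochastic Process. Appl.* 117 (2007).

[T] L. Teyssier, Limit profile for random transpositions, *Ann. Probab.* 48 (2020).

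[W] D. B. Wilson, Mixing times of lozenge tiling and card shuffling Markov chains, *Ann. Appl. Probab.* 14 (2004).
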